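# Time-dependent correlation functions of the quantum nonlinear Schrödinger model at finite coupling

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the repulsive quantum nonlinear Schrödinger (QNLS) model in the thermodynamic limit. We prove that the time-dependent two-point functions of the field, of the density and of every normally ordered monomial in the fields are given by explicit, absolutely convergent series of multiple integrals. The result holds at every coupling and density and at all real times $t\neq0$. It covers every sequence of eigenstates whose rapidity distribution converges and has a bounded Gaussian moment, in particular ground states and thermal states. The main step is to write Slavnov's determinant as a sum of Boltzmann weights of a Coulomb gas and to show that this gas is stable.

## 1. Introduction

The QNLS model of Lieb and Liniger [15] consists of $N$ bosons on a circle of length $L$ with Hamiltonian
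$$H_\gamma=-\Delta+2\gamma\sum_{j<k}\delta(x_j-x_k).$$
We assume $\gamma>0$. The dilation $x\mapsto\gamma x$ turns $H_\gamma$ into $\gamma^2H_1$. Since the density will be arbitrary, we put $\gamma=1$ without loss of generality.

The eigenfunctions can be constructed by the quantum inverse scattering method or from the degenerate affine Hecke algebra, and Vlaar [21] connects the two constructions. Our subject is the use of these eigenfunctions to compute correlation functions when $N$ and $L$ tend to infinity together.

**Notation.** We write
$$f(u,v)=1+\frac{i}{u-v},\qquad S(u)=\frac{u-i}{u+i},\qquad K(u)=\frac{2}{1+u^2},\qquad \mathcal N(\mathbf z)=\prod_{k\ne l}f(z_k,z_l).$$
Thus $S(u-v)=f(v,u)/f(u,v)$ and $S'/S=iK$. When a scalar argument is replaced by a tuple, the product over its entries is meant.

### 1.1 Bethe wavefunctions, norms and completeness

We identify the $N$-particle sector with $L^2$ of the alcove $0<x_1<\dots<x_N<L$. The Bethe wavefunction is
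$$\Psi_{\boldsymbol\lambda}(\mathbf x)=\sum_{w\in S_N}\prod_{j<k}f(\lambda_{wj},\lambda_{wk})\,e^{i\sum_j\lambda_{wj}x_j},\tag{1.1}$$
an entire function of $\boldsymbol\lambda$. The Bethe ansatz equations
$$Y(\lambda_j)=2\pi I_j,\qquad Y(u)=Lu+\sum_k2\arctan(u-\lambda_k),\tag{1.2}$$
have exactly one real solution for each $\mathbf I\in\mathbb R^N$ [22]. We call the solution, up to order, a *Bethe state* if the $I_j$ are distinct elements of $\mathbb Z+\frac{N-1}2$.

Dorlas [2] proved that the Bethe states give an orthogonal basis of eigenfunctions, with energy $\sum\lambda_j^2$ and momentum $\sum\lambda_j$. Korepin [8] proved Gaudin's formula
$$\|\Psi_{\boldsymbol\lambda}\|^2=\mathcal N(\boldsymbol\lambda)\det\big(D_j\delta_{jk}-K(\lambda_j-\lambda_k)\big),\qquad D_j=L+\sum_{k=1}^NK(\lambda_j-\lambda_k).\tag{1.3}$$

### 1.2 Correlation functions

The quantum field acts by $(\Phi(0)F)(\mathbf x)=F(0,\mathbf x)$. Fix integers $a,b\ge0$ and let $O=\Phi^*(0)^a\Phi(0)^b$. Its matrix elements are
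$$\langle\boldsymbol\mu|O|\boldsymbol\lambda\rangle=\langle\Phi(0)^a\Psi_{\boldsymbol\mu},\Phi(0)^b\Psi_{\boldsymbol\lambda}\rangle,$$
with the inner product antilinear in the first argument. The two-point function $\langle O(x,t)^*O(0,0)\rangle$ in the Bethe state $\boldsymbol\lambda$ is
$$C_{\boldsymbol\lambda}(x,t)=\sum_{\boldsymbol\mu}\frac{|\langle\boldsymbol\mu|O|\boldsymbol\lambda\rangle|^2}{\|\Psi_{\boldsymbol\mu}\|^2\|\Psi_{\boldsymbol\lambda}\|^2}\,\frac{\mathsf e(\boldsymbol\lambda)}{\mathsf e(\boldsymbol\mu)}=\int e^{ikx-i\omega t}\,\Omega_{\boldsymbol\lambda}(dk\,d\omega),\qquad \mathsf e(u)=e^{itu^2-ixu}.\tag{1.4}$$
The sum runs over the Bethe states with $N+a-b$ particles and converges for $\operatorname{Im}t<0$. The positive measure $\Omega_{\boldsymbol\lambda}$ records the momentum and energy transfer. For $O=\Phi^*\Phi$ it is the dynamical structure factor. For $O=\Phi$ it has mass $N/L$, so that (1.4) also converges for real $t$. In general the real-time function is the boundary value from $\operatorname{Im}t<0$.

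For impenetrable bosons the thermodynamic limit of the field correlation function is a Fredholm minor [14, 9], and its asymptotics are still being studied [4]. At finite coupling several representations have been derived:

- determinants containing auxiliary quantum fields [7];
- contour integral "master equations" and multidimensional Fredholm series [6, 10, 12];
- series of LeClair–Mussardo type [13, 17, 19].

Their use in the thermodynamic limit rests on assumptions of convergence. Kozlowski [10] records the convergence of such series away from the free-fermion point as an open problem, and it is explicitly assumed in [12]. Numerical work sums (1.4) at finite size [1]. To our knowledge, no series for the time-dependent correlation functions has been proved to converge at finite repulsive coupling and positive density.

### 1.3 Present work

In Definition 2.4 we introduce functions $\varphi_n(\lambda_1,\dots,\lambda_n;x,t)$. Each is an $(n+a-b)$-fold contour integral of an explicit rational function times a Gaussian, and depends neither on $L$ nor on the state. For a finite positive measure $\rho$ on $\mathbb R$ put $\mathsf m=\rho/(1+K*\rho)$ and
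$$\mathcal C_\rho(x,t)=\frac1{\det(1-K\mathsf m)}\sum_{n\ge b}\frac1{n!}\int_{\mathbb R^n}\varphi_n(\boldsymbol\lambda;x,t)\,\mathsf m(d\lambda_1)\cdots\mathsf m(d\lambda_n).\tag{1.5}$$
The denominator is the Fredholm determinant of the kernel $K(u-v)$ on $L^2(\mathsf m)$.

**Theorem 1.1 (Correlation functions in the thermodynamic limit).** *Consider a sequence of Bethe states $\boldsymbol\lambda$ with $L\to\infty$. Suppose that $\rho_L=L^{-1}\sum_j\delta_{\lambda_j}$ converges weakly to $\rho$, and that $\int e^{\beta u^2}d\rho_L$ is bounded for some $\beta>0$.*

1. *The series (1.5) converges absolutely and locally uniformly on*
$$\mathcal D=\{(x,t):x\in\mathbb R,\ -\beta<\operatorname{Im}t\le0,\ t\ne0\}.$$
*On compact subsets its $n$-th term is $O(C^nn^{-n/3})$.*
2. *For $-\beta<\operatorname{Im}t<0$ we have $C_{\boldsymbol\lambda}(x,t)\to\mathcal C_\rho(x,t)$. There is a measure $\Omega$ such that $e^{-\eta\omega}\Omega_{\boldsymbol\lambda}\to e^{-\eta\omega}\Omega$ weakly for $0<\eta<\beta$. The boundary value of its Fourier–Laplace transform at any real $t\neq0$ is the series (1.5).*
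3. *For $O=\Phi$ the functions $C_{\boldsymbol\lambda}(x,t)$ themselves converge for all real $x$ and $t$. The limit is continuous and equals (1.5) for $t\ne0$.*

**Corollary 1.2 (Ground states and Gibbs states).**

1. *The theorem applies, for every $\beta$, to the ground states at any limiting density. Here $2\pi\mathsf m$ is Lebesgue measure on the Fermi interval.*
2. *Let $\boldsymbol\lambda$ be drawn from the grand canonical Gibbs distribution, with any inverse temperature $\beta$ and chemical potential. Then the convergence of $C_{\boldsymbol\lambda}$ in parts 2 and 3 holds in probability, with $\mathsf m=\vartheta(u)\,du/2\pi$ and $\vartheta$ the Yang–Yang occupation function. The thermal Green function $\langle\Phi^*(x,t)\Phi(0,0)\rangle$ converges for all real $x,t$, and its limit is (1.5) for $t\neq0$.*

The integrand of $\varphi_n$ contains about $n^2$ factors. Bounding them one at a time gives $e^{Cn^2}$, which $1/n!$ cannot compensate. We avoid this by splitting the integrand into $C^n$ products whose logarithms are Coulomb energies.

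Several ingredients come from earlier work. The contour integral for the sum over $\boldsymbol\mu$ is a variant of the master equation [6]. The expansion in the $D_j$ follows Korepin's method [8], as used for mean values in [17]. Comparison with a Coulomb gas underlies Kozlowski's convergence proof for vacuum form factor expansions in the sinh-Gordon model [11]. The smearing of charges goes back to Onsager [16].

### 1.4 Outline

Section 2 expands the form factors and defines $\varphi_n$. Section 3 gives an exact expansion of (1.4) in finite volume. Section 4 contains the main estimate, and Section 5 proves the theorem and the corollary. We close with some open problems. The calculations for Gibbs states are in the appendix.

## 2. Form factors

### 2.1 Slavnov's determinant as a sum of products

Let $\boldsymbol\lambda$ be $n\ge b$ distinct real numbers and let $Q(z)=\prod_j(z-\lambda_j)$. For an indeterminate $X$ put
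$$w_0(z,X)=\frac{Q(z-i)+X^{-1}Q(z+i)}{Q(z)},\qquad w_{-1}=-1,\qquad w_1=-X^{-1}.$$

**Definition 2.1.** For tuples $\mathbf z,\mathbf X$ of a common length $r$ let
$$A(\mathbf z;\mathbf X|\boldsymbol\lambda)=\sum_{\sigma\in\{-1,0,1\}^r}\prod_kw_{\sigma_k}(z_k,X_k)\prod_{k<l}\Big(1+\frac{i(\sigma_k-\sigma_l)}{z_k-z_l}\Big).$$
For tuples of length $M=n+a-b$ let
$$F(\mathbf z;\mathbf X|\boldsymbol\lambda)=a!\,b!\sum_{|E|=a}f(\mathbf z_{E^c},\mathbf z_E)\,A(\mathbf z_{E^c};\mathbf X_{E^c}|\boldsymbol\lambda).$$
We call the variables in $E$ *marked*, and $\sigma_k$ the *label* of an unmarked variable.

**Proposition 2.2.** *If $\boldsymbol\lambda$ is a Bethe state and $\mathbf z$ is real, then $\langle\mathbf z|O|\boldsymbol\lambda\rangle=F(\mathbf z;\mathbf X|\boldsymbol\lambda)$ with $X_k=e^{iLz_k}$. In particular this expression is entire in $\mathbf z$.*

*Proof.* Put $\tau(z)=w_0(z,e^{iLz})$, which is $e^{-iLz/2}$ times the transfer matrix eigenvalue. Slavnov's formula [20], written in the Jacobian form of [5], states that
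$$\langle\Psi_{\mathbf z},\Psi_{\boldsymbol\lambda}\rangle=\frac{\det\big(\partial\tau(z_k)/\partial\lambda_j\big)}{\det\big((z_k-\lambda_j)^{-1}\big)}.$$
For a polynomial $p$ let
$$(\mathsf Dp)(z)=\tau(z)p(z)-p(z-i)-e^{-iLz}p(z+i).$$
With $p_j=Q/(z-\lambda_j)$ we have $\partial\tau/\partial\lambda_j=\mathsf Dp_j/Q$. The ratio is therefore $\det(\mathsf Dp_j(z_k))/\det(p_j(z_k))$. It is unchanged if the $p_j$ are replaced by another basis of the polynomials of degree less than $N$. This gives the case $b=0$ of
$$\langle\Psi_{\mathbf z},\Phi(0)^b\Psi_{\boldsymbol\lambda}\rangle=b!\,\frac{\det\big((\mathsf Dz^{j-1})(z_k)\big)_{j,k\le r}}{\det(z_k^{j-1})_{j,k\le r}},\qquad r=N-b.\tag{2.1}$$

To pass from $b$ to $b+1$ (compare [18]), continue both sides analytically and let $z_r\to-i\infty$. By (1.1), $iz_r$ times the left side tends to the left side for $b+1$. On the right,
$$\mathsf Dz^{j-1}=-i(N-j+1)z^{j-2}(1+o(1)).$$
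Only the entry $j=r$ contributes to leading order, and it supplies the factor $N-r+1=b+1$. This proves (2.1).

By multilinearity and Vandermonde's formula, the right side of (2.1) is $b!\,A$. Finally, (1.1) and the identity $\sum_{w\in S_a}\prod_{j<k}f(z_{wj},z_{wk})=a!$ give
$$\Phi(0)^a\Psi_{\mathbf z}=a!\sum_{|E|=a}f(\mathbf z_E,\mathbf z_{E^c})\Psi_{\mathbf z_{E^c}}.$$
Complex conjugation exchanges the real arguments of $f$, and the result follows. ∎

Let $F^\sharp$ be obtained from $F$ by replacing $i$ by $-i$ and each $X_k$ by $X_k^{-1}$. Define rational functions $W_{\mathbf m}$ by
$$\frac{F\,F^\sharp}{\mathcal N(\boldsymbol\lambda)\mathcal N(\mathbf z)}=\sum_{\mathbf m\in\{-1,0,1\}^M}W_{\mathbf m}(\mathbf z|\boldsymbol\lambda)\prod_kX_k^{m_k}.\tag{2.2}$$
The factor $1/\mathcal N(\mathbf z)$ cancels the poles at $z_k=z_l$ term by term. Hence the only singularities of $W_{\mathbf m}$ for $|\operatorname{Im}z_k|<\frac12$ are poles of order at most two at $z_k=\lambda_j$. Away from these poles, $W_{\mathbf m}$ is bounded on every smaller closed polystrip.

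**Lemma 2.3 (The double pole).** *Let $m_k=-1$ and $\nu=\lambda_j$. Let primes denote the deletion of $z_k$, $m_k$ and $\lambda_j$. Then*
$$\lim_{z_k\to\nu}(z_k-\nu)^2W_{\mathbf m}(\mathbf z|\boldsymbol\lambda)=-\frac{f(\nu,\boldsymbol\lambda')}{f(\boldsymbol\lambda',\nu)}\,W_{\mathbf m'}(\mathbf z'|\boldsymbol\lambda')\prod_{l\ne k}S(z_l-\nu)^{m_l}.$$
*If $n=b$, the right side is to be read as zero.*

*Proof.* A double pole requires label $0$ for $z_k$ in both $F$ and $F^\sharp$. Since $m_k=-1$, each of them contributes
$$Q(z_k+i)/Q(z_k)\sim if(\nu,\boldsymbol\lambda')/(z_k-\nu).$$
Now collect the factors of $F$ which link another variable $z_l$ to $z_k=\nu$ or to $\lambda_j$. They equal $f(z_l,\nu)$ in the terms containing $X_l^{-1}$, and $f(\nu,z_l)$ in all other terms. So they multiply $F(\mathbf z';\mathbf X'|\boldsymbol\lambda')$ by $f(\nu,\mathbf z')$ and replace $X_l$ by $X_lS(z_l-\nu)$.

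In $F^\sharp$ the same replacement occurs, with the factor $f(\mathbf z',\nu)$. Dividing by $\mathcal N(\boldsymbol\lambda)\mathcal N(\mathbf z)$ gives the claim. ∎

### 2.2 The coefficients of the series

Put
$$\xi(z)=-\prod_{j=1}^nS(z-\lambda_j),\qquad\Theta_k=\prod_{l\ne k}S(z_k-z_l),$$
and define $B^\pm_{m,k}$ by the following table.

| | $m=-1$ | $m=0$ | $m=1$ |
|---|---|---|---|
| $B^+_{m,k}$ | $\xi(z_k)+\Theta_k$ | $1$ | $0$ |
| $B^-_{m,k}$ | $-\xi(z_k)$ | $0$ | $\Theta_k^{-1}$ |

Let $0<\varepsilon<\frac12$. For $\operatorname{Im}t<0$ let $\Gamma_\pm=\mathbb R\pm i\varepsilon$, oriented from left to right.

For $\operatorname{Re}t\ne0$ we also use *bent* contours. They agree with $\mathbb R\pm i\varepsilon$ for $|\operatorname{Re}z|<R$, where $R=1+\max_j|\lambda_j|$. For $|\operatorname{Re}z|>R$ they follow that line $\operatorname{Im}z=\pm\varepsilon$ on which $\operatorname{Re}t\,\operatorname{Re}z\,\operatorname{Im}z<0$. A vertical segment joins the pieces.

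**Definition 2.4.** With $M=n+a-b$,
$$\varphi_n(\boldsymbol\lambda;x,t)=\frac1{M!}\sum_{\mathbf m}\sum_{\boldsymbol\alpha\in\{\pm\}^M}\int_{\Gamma_{\alpha_1}}\!\!\cdots\int_{\Gamma_{\alpha_M}}W_{\mathbf m}(\mathbf z|\boldsymbol\lambda)\,\frac{\mathsf e(\boldsymbol\lambda)}{\mathsf e(\mathbf z)}\prod_{k=1}^MB^{\alpha_k}_{m_k,k}\frac{dz_k}{2\pi}.$$

By Cauchy's theorem, $\varphi_n$ does not depend on $\varepsilon$, is unchanged when $R$ is increased, and has the same value for straight and bent contours when both apply. It is symmetric in $\boldsymbol\lambda$ and extends continuously to $\mathbb R^n\times\mathcal D$. Because of the factor $1/\mathcal N(\boldsymbol\lambda)$, it vanishes when two $\lambda_j$ coincide.

**Example 2.5 ($O=\Phi$, $n=1,2$).** We have $\varphi_1=\mathsf e(\lambda_1)$. With $A_\pm=Q(z\pm i)/Q(z)-1$,
$$\varphi_2=\frac{\mathsf e(\boldsymbol\lambda)}{\mathcal N(\boldsymbol\lambda)}\left(\int_{\Gamma_+}\frac{(1+\xi)A_+^2+2A_+A_-}{\mathsf e(z)}\frac{dz}{2\pi}+\int_{\Gamma_-}\frac{A_-^2-\xi A_+^2}{\mathsf e(z)}\frac{dz}{2\pi}\right).$$
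At $x=t=0$ the residues at $\lambda_j-i$ give $\varphi_2=2K(\lambda_1-\lambda_2)-4$. If $\rho=\rho_L$ comes from a two-particle Bethe state, (1.5) then becomes
$$\frac{D_1+D_2+\varphi_2}{L\big(L+2K(\lambda_1-\lambda_2)\big)}=\frac2L,$$
which is the density, as it should be.

## 3. The sum over intermediate states

In this section $L$ is finite, $\boldsymbol\lambda$ is a Bethe state and $\operatorname{Im}t<0$. We write $\oint=\int_{\mathbb R-i\varepsilon}-\int_{\mathbb R+i\varepsilon}$ in each variable.

For a subset $T$ of the rapidities put
$$X_T(z)=e^{iLz}\prod_{\lambda_j\notin T}S(z-\lambda_j),\qquad\xi_T(z)=-\prod_{\lambda_j\in T}S(z-\lambda_j).$$
The product $X_T\xi_T$ does not depend on $T$. By (1.2) it equals $1$ at each $\lambda_j$, and its logarithmic derivative there is $iD_j$.

We have $|S|\le1$ above the real axis and $|S|\ge1$ below it. Hence
$$|\Theta_kX_T(z_k)|^{\pm1}\le e^{-L\varepsilon}\quad\text{if }\operatorname{Im}z_k=\pm\varepsilon\text{ and all }|\operatorname{Im}z_l|\le\varepsilon.\tag{3.1}$$

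**Lemma 3.1.** *Let $h(\mathbf z)=FF^\sharp/\mathsf e(\mathbf z)$ with $X_k=e^{iLz_k}$, and let $M=N+a-b$. Then*
$$\sum_{\boldsymbol\mu}\frac{h(\boldsymbol\mu)}{\|\Psi_{\boldsymbol\mu}\|^2}=\frac1{M!}\oint\frac{h(\mathbf z)}{\mathcal N(\mathbf z)}\prod_{k=1}^M\frac1{\Theta_ke^{iLz_k}-1}\frac{dz_k}{2\pi}.$$

*Proof.* The left sides of the $M$-particle equations (1.2) define a diffeomorphism of $\mathbb R^M$. It differs from $\mathbf z\mapsto L\mathbf z$ by a bounded map. Its Jacobian matrix is the matrix in (1.3), which is at least $L$ times the identity. So all derivatives of its inverse are bounded.

The function $h/\mathcal N$ is holomorphic, with Gaussian decay, in the polystrip $|\operatorname{Im}z_k|\le\varepsilon$. Equal quantum numbers give equal rapidities, and there $h/\mathcal N$ vanishes because $h$ is entire.

We may therefore sum over all $\mathbf I\in(\mathbb Z+\frac{M-1}2)^M$, divide by $M!$, and apply Poisson summation. By (1.3) the Jacobian cancels, and we obtain
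$$\frac1{M!}\sum_{\mathbf r\in\mathbb Z^M}\int_{\mathbb R^M}\frac{h(\mathbf z)}{\mathcal N(\mathbf z)}\prod_k\big(\Theta_ke^{iLz_k}\big)^{r_k}\frac{dz_k}{2\pi}.$$
Move $z_k$ to $\mathbb R+i\varepsilon$ if $r_k\ge0$ and to $\mathbb R-i\varepsilon$ otherwise. By (3.1) the geometric series can now be summed. ∎

For $|T|=n\ge b$ and $M=n+a-b$ define
$$\kappa^T_{m,k}=\frac{X_T(z_k)^m}{\Theta_kX_T(z_k)-1}-\delta_{m,-1}\big(\xi_T(z_k)-X_T(z_k)^{-1}\big),$$
$$\mathcal I_T=\frac1{M!}\sum_{\mathbf m}\oint W_{\mathbf m}(\mathbf z|T)\,\frac{\mathsf e(T)}{\mathsf e(\mathbf z)}\prod_k\kappa^T_{m_k,k}\frac{dz_k}{2\pi}.$$
By (3.1) the integrand is holomorphic near the contours. The derivative of $\mathcal I_T$ with respect to $\varepsilon$ is thus an integral of total derivatives, so $\mathcal I_T$ does not depend on $\varepsilon$.

Including the orientation sign, direct substitution gives on $\mathbb R\pm i\varepsilon$
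$$\mp\kappa^T_{m,k}=B^\pm_{m,k}+r_k\Theta_k^{-m},\qquad r_k=\frac{1}{(\Theta_kX_T(z_k))^{\mp1}-1},\qquad|r_k|\le\frac1{e^{L\varepsilon}-1}.\tag{3.2}$$

**Proposition 3.2 (Exact expansion in finite volume).** *Let $\mathsf m_L=\sum_jD_j^{-1}\delta_{\lambda_j}=\rho_L/(1+K*\rho_L)$. Then*
$$C_{\boldsymbol\lambda}(x,t)=\frac1{\det(1-K\mathsf m_L)}\sum_{|T|\ge b}\mathcal I_T\prod_{\lambda_j\in T}D_j^{-1}.$$

*Proof.* The determinant in (1.3) equals $\det(1-K\mathsf m_L)\prod_jD_j$. By Proposition 2.2 and Lemma 3.1, its product with $C_{\boldsymbol\lambda}$ is the integral defining $\mathcal I_T$ for $T=\boldsymbol\lambda$, with each $\kappa^T_{m,k}$ replaced by
$$\kappa^T_{m,k}+\delta_{m,-1}\big(\xi_T-X_T^{-1}\big)(z_k).\tag{3.3}$$
Multiply out, and consider a variable $z_k$ for which the second summand was chosen.

By (3.1), the denominators attached to the other variables do not vanish as $z_k$ ranges over the strip. So the $z_k$-integral is a sum of residues at the points $\nu=\lambda_j\in T$. Put $T'=T\setminus\{\nu\}$. Then
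$$\xi_T(z_k)-X_T(z_k)^{-1}\sim\frac{iD_j(z_k-\nu)}{X_T(\nu)},\qquad X_T(\nu)=\frac{f(\nu,T')}{f(T',\nu)}.$$
By Lemma 2.3, the contribution of $\nu$ to $\oint dz_k/2\pi$ is obtained by setting $z_k=\nu$ and replacing $W_{\mathbf m}\cdot(\xi_T-X_T^{-1})(z_k)$ by
$$D_j\,W_{\mathbf m'}(\mathbf z'|T')\prod_{l\neq k}S_l^{m_l},\qquad S_l=S(z_l-\nu).$$

At $z_k=\nu$ we have $\Theta_l=\Theta_l'S_l$, $X_T(z_l)S_l=X_{T'}(z_l)$ and $\xi_T(z_l)=\xi_{T'}(z_l)S_l$. Hence $S_l^{m_l}$ converts each summand of (3.3) for $T$ into the same summand for $T'$. Also $\mathsf e(\nu)$ cancels. The step can therefore be repeated.

If the second summand is chosen for $r$ given variables, each set of $r$ rapidities is removed in $r!$ ways, with weight $\prod D_j$. Since $\binom Mr r!/M!=1/(M-r)!$, the total is $\sum_T\mathcal I_T\prod_{\lambda_j\notin T}D_j$. ∎

## 4. The Coulomb gas estimate

We now bound the integrands, on contours which approach the real axis as $n$ grows. Let $n\ge\max(1,b)$, $M=n+a-b$, $z_k=u_k+iy_k$, and
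$$\varepsilon=\varepsilon_n=\tfrac1{10}n^{-2/3},\qquad\delta=\tfrac1{30}n^{-5/6}.$$
In this section constants depend only on $a$ and $b$.

**Proposition 4.1 (Main estimate).** *Choose $\chi_k\in\{\xi(z_k),\Theta_k\}$ for each $k$. Suppose that each $z_k$ satisfies either $|y_k|=\varepsilon$, or $|y_k|\le\varepsilon$ and $|u_k|\ge1+\max_j|\lambda_j|$. Then*
$$\Big|W_{\mathbf m}(\mathbf z|\boldsymbol\lambda)\prod_k\chi_k^{-m_k}\Big|\le C^nn^{5n/3}\prod_{j=1}^n(1+\lambda_j^2)\prod_{k=1}^M\frac{1+\varepsilon^2u_k^2}{1+u_k^2}.$$

Until Section 4.3 we assume that $|y_k|=\varepsilon$ for all $k$.

Multiplying out (2.2) writes $W_{\mathbf m}\prod\chi_k^{-m_k}$ as a sum of at most $C^n$ products. Fix one of them and call it $\mathcal T$. It specifies, for both $F$ and $F^\sharp$, the marked variables, the labels, and one summand of each $w_0$. We call $z_k$ *ordinary* if it has label $0$ on both sides.

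**Notation.** Let $\Lambda=\sum\delta_{\lambda_j}$. Using the labels in $F$, let $U$ and $V$ be the counting measures of the $u_k$ with label $0$ and with $y_k=\varepsilon$ and $y_k=-\varepsilon$, respectively. Let $Z_\pm$ be the counting measures of the $u_k$ with label $\pm1$, and put
$$\Sigma=\Lambda-U-V.$$
A superscript $\sharp$ refers to the labels in $F^\sharp$. For $s>0$ we write
$$\hat\mu=\int e^{isu}d\mu(u),\qquad q=e^{-s},\qquad p=e^{-\varepsilon s},\qquad d=e^{-\delta s}.$$

Define
$$P=\prod_{\text{like pairs}}\frac{|w|}{|\operatorname{Re}w+i|}\ \prod_{(\lambda,0)}\frac{|\operatorname{Re}w+i|}{|w|}\ \prod_{(+1,-1)}\frac{|\operatorname{Re}w+2i|}{|\operatorname{Re}w+i|},$$
where $w$ is the difference of the two points of a pair. A like pair consists of two $\lambda$'s or of two $z$'s with the same label. The other products run over the pairs of the indicated types.

### 4.1 Reduction to the real axis

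**Lemma 4.2.** *We have $\log|\mathcal T|\le\log P+\mathcal G+\log P^\sharp+\mathcal G^\sharp+Cn$, where*
$$\mathcal G=\int_0^\infty q\Big(C\varepsilon n\big(|\hat\Sigma|+|\hat Z_+|+|\hat Z_-|\big)+\varepsilon\big(|\hat U|^2+|\hat V|^2\big)\Big)ds.$$

*Proof.* Up to a constant, $|\mathcal T|$ is a product of factors $|w+ir|^{\pm1}$ with $r\in\{0,\pm1,\pm2\}$. Each pair of points contributes boundedly many of them.

Replace $w$ by $\operatorname{Re}w$ in the factors with $r\ne0$. Then the $\chi_k$ become unimodular. Assign the square root of what remains of $|\mathcal N(\boldsymbol\lambda)\mathcal N(\mathbf z)|^{-1}$ to each of $F$ and $F^\sharp$. Pairs with labels $(0,\pm1)$ now contribute $1$, and so do pairs with exactly one marked variable. Pairs of marked variables contribute at most $1$. The result is at most $CPP^\sharp$.

The error of the replacement is given by
$$\log|w+ir|-\log|\operatorname{Re}w+ir|=\frac{r\operatorname{Im}w}{(\operatorname{Re}w)^2+r^2}+O(\varepsilon^2).$$
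The quadratic errors add up to $O(\varepsilon^2n^2)=O(n)$.

For the linear terms, let $\omega_\pm$ count the ordinary variables with $y_k=\pm\varepsilon$, and let $\omega_*$ count the other variables. The pairs containing a non-ordinary variable contribute at most $C\varepsilon n\|K*\omega_*\|_\infty$.

For an ordinary variable, the two chosen summands of $w_0$ and the factor $\chi_k^{-m_k}$ combine to
$$\pm\frac{Q(z_k+i)Q(z_k-i)}{Q(z_k)^2}\Big(\frac{\chi_k}{\xi(z_k)}\Big)^{-m_k}.$$
So among the remaining pairs the linear terms for $r=1$ and $r=-1$ cancel, except for those in $\Theta_k/\xi(z_k)$. Since $\log|S(w)|=-K(\operatorname{Re}w)\operatorname{Im}w+O(\varepsilon^2)$, these add up, for a given $k$, to
$$y_k\,K*(\Lambda-\omega_+-\omega_-)(u_k)+\varepsilon\,K*(\omega_+-\omega_-)(u_k).\tag{4.1}$$

We have $0\le U+V-\omega_+-\omega_-\le\omega_*$. Apart from at most $2a$ marked points, $\omega_*\le Z_++Z_-+Z_+^\sharp+Z_-^\sharp$. Moreover $K>0$ and $K(u)=2\int_0^\infty q\cos(su)\,ds$, so that
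$$\|K*\mu\|_\infty\le2\int_0^\infty q|\hat\mu|\,ds.$$
Hence the non-ordinary pairs and the first terms of (4.1) are bounded by $Cn$ plus the parts of $\mathcal G+\mathcal G^\sharp$ with coefficient $C\varepsilon n$.

For the second term of (4.1), write $K=g*g$ with $g$ a positive multiple of a Poisson kernel, and put $g_\pm=g*\omega_\pm\ge0$. Then
$$\sum_{k\text{ ordinary}}|K*(\omega_+-\omega_-)(u_k)|\le\int(g_++g_-)|g_+-g_-|\le\int(g_+^2+g_-^2).$$
Since $\omega_+\le U$ and $\omega_-\le V$, the last integral is at most $2\int_0^\infty q(|\hat U|^2+|\hat V|^2)\,ds$. The same bound holds with $U^\sharp,V^\sharp$. Averaging the two bounds finishes the proof. ∎

### 4.2 Stability

We shall use
$$\log\frac{|u+ic|}{|u+ic'|}=\int_0^\infty(e^{-c's}-e^{-cs})\cos(su)\frac{ds}s\qquad(c,c'>0).\tag{4.2}$$
The decay in $u_k$ claimed in Proposition 4.1 will come from the nonnegative function
$$\psi(u)=\log\frac{u^2+\varepsilon^{-2}}{u^2+1}=\int_0^\infty\tilde\psi(s)\cos(su)\,ds,\qquad0\le\tilde\psi\le2q\min(\varepsilon^{-1},s^{-1}).$$

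**Lemma 4.3.** *We have*
$$\log P+\mathcal G+\int_0^\infty\tilde\psi\,|\hat\Sigma|\,ds\le\tfrac12(n+M)\log(1/\delta)+Cn.$$

*Proof.* For a pair within one of $\Lambda$, $U$, $V$ we use $|w|\le|\operatorname{Re}w+i\delta|$. For the other like pairs we use $|w|\le|\operatorname{Re}w+2i\varepsilon|$. For pairs $(\lambda,0)$ we have $|w|=|\operatorname{Re}w+i\varepsilon|$.

Apply (4.2) and complete the double sums by their diagonal terms. This gives
$$\log P\le\tfrac12(n+M)\log(1/\delta)-\int_0^\infty\big(\mathcal Q_0-q|\hat\Sigma|^2+\mathcal Q_1\big)\frac{ds}{2s},$$
where
$$\mathcal Q_0=d\big(|\hat\Lambda|^2+|\hat U|^2+|\hat V|^2\big)+2p^2\operatorname{Re}\hat U\overline{\hat V}-2p\operatorname{Re}\hat\Lambda\overline{(\hat U+\hat V)},$$
$$\mathcal Q_1=(p^2-q)\big(|\hat Z_+|^2+|\hat Z_-|^2\big)-2(q-q^2)\operatorname{Re}\hat Z_+\overline{\hat Z_-}.$$

Put $\Xi=\hat\Lambda-(p/d)(\hat U+\hat V)$, so that $|\hat\Sigma|\le|\Xi|+\varepsilon sM$. Completing the square gives
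$$\mathcal Q_0\ge d|\Xi|^2+(d+p^2-2p^2/d)\big(|\hat U|^2+|\hat V|^2\big),$$
and
$$d+p^2-2p^2/d\ \ge\ d-p^2/d^2\ \ge\ (2\varepsilon-3\delta)s\,p^2.$$
Similarly $\mathcal Q_1\ge(p^2-2q+q^2)(|\hat Z_+|^2+|\hat Z_-|^2)$, and
$$p^2-2q+q^2=q\big(e^{(1-2\varepsilon)s}+e^{-s}-2\big)\ge qs\big(\tfrac s4-2\varepsilon\big).$$
It remains to show that three kinds of integrals are at most $Cn$.

*The neutral combination.* With $h=C\varepsilon nq+\tilde\psi$, let
$$J_1=\int_0^\infty\Big(\frac{q|\hat\Sigma|^2-d|\Xi|^2}{2s}+h|\hat\Sigma|\Big)ds.$$
Since $(d-q)/2s\ge q/4$, the integrand is at most
$$-\tfrac q4|\Xi|^2+(h+\varepsilon Mq)|\Xi|+\varepsilon^2M^2sq+\varepsilon Msh\ \le\ \frac{(h+\varepsilon Mq)^2}q+\varepsilon^2M^2sq+\varepsilon Msh.$$
Thus $J_1\le C(\varepsilon^2n^2+\varepsilon^{-1})\le Cn$.

*The dipoles.* Let
$$J_2=\int_0^\infty\big(\varepsilon q-(\varepsilon-\tfrac32\delta)p^2\big)\big(|\hat U|^2+|\hat V|^2\big)ds.$$
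The coefficient is at most $\frac32\delta$. It is nonpositive for $s\ge6\delta/\varepsilon$, because $q/p^2\le e^{-s/2}$ and $3\delta\le\varepsilon$. Thus $J_2\le9\delta^2M^2/\varepsilon\le Cn$.

*The shifted charges.* For $Z=Z_\pm$ let
$$J_3=\int_0^\infty q\Big(-\big(\tfrac s8-\varepsilon\big)|\hat Z|^2+C\varepsilon n|\hat Z|\Big)ds.$$
The integrand is at most $C\varepsilon n^2$ for $s\le16\varepsilon$, and at most $C\varepsilon^2n^2q/s$ for $s\ge16\varepsilon$. Thus $J_3\le C\varepsilon^2n^2\log(1/\varepsilon)\le Cn$. ∎

**Remark 4.4.** In $J_2$ the terms of order $\varepsilon$ cancel exactly at $s=0$. The growth of the scattering factors off the real axis is only just balanced by the energy of the dipoles formed by the $z_k$ and the $\lambda_j$. This is why Lemma 4.2 has to keep the exact coefficient of $|\hat U|^2+|\hat V|^2$.

### 4.3 Proof of the main estimate

Since $\psi\ge0$,
$$\sum_j\psi(\lambda_j)-\sum_k\psi(u_k)\le\int\psi\,d\Sigma\le\int_0^\infty\tilde\psi\,|\hat\Sigma|\,ds.$$
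Lemmas 4.2 and 4.3 therefore give
$$|\mathcal T|\le C^n\delta^{-(n+M)}\prod_je^{-\psi(\lambda_j)}\prod_ke^{\psi(u_k)}.$$
Now $e^{-\psi(u)}\le\varepsilon^2(1+u^2)$, $e^{\psi(u)}=\varepsilon^{-2}(1+\varepsilon^2u^2)/(1+u^2)$ and $M-n=a-b$. Summing over $\mathcal T$ proves Proposition 4.1 when all $|y_k|=\varepsilon$.

For the remaining points consider
$$W_{\mathbf m}\prod_k\chi_k^{-m_k}\ \prod_k\Big(\frac{z_k+i}{\varepsilon z_k+i}\Big)^2\ \prod_{j,k}\tanh^2\frac{\pi(z_k-\lambda_j)}{4\varepsilon}.$$
This function is holomorphic and bounded on the polystrip $|y_k|\le\varepsilon$. The hyperbolic tangents have modulus one for $|y_k|=\varepsilon$. By the Phragmén–Lindelöf principle in each variable, the function is bounded throughout the polystrip by $C^nn^{5n/3}\prod(1+\lambda_j^2)$.

At the points allowed in the proposition, the product of the hyperbolic tangents has modulus at least $\tanh(\pi/4\varepsilon)^{2nM}$. This is bounded below uniformly in $n$, and the proposition follows. ∎

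## 5. The thermodynamic limit

**Lemma 5.1 (Growth of the coefficients).** *For $(x,t)$ in a compact subset of $\mathcal D$ there are $C$ and $\beta'<\beta$ such that, for $n\ge1$,*
$$|\varphi_n(\boldsymbol\lambda;x,t)|\le C^nn^{2n/3}\prod_je^{\beta'\lambda_j^2}.$$
*For fixed $(x,t)\in\mathcal D$ with $\operatorname{Im}t<0$, and for $|T|=n$ with $L\varepsilon_n\ge1$, the difference $|\mathcal I_T-\varphi_n(T;x,t)|$ obeys the same bound with an additional factor $e^{-L\varepsilon_n}$.*

*Proof.* Take $\varepsilon=\varepsilon_n$. Each $B^\pm_{m,k}$ is a sum of at most two terms $\pm\chi_k^{-m}$, so Proposition 4.1 applies. Also $1/M!\le C^nn^{-n}$ and $|\mathsf e(\lambda_j)|=e^{|\operatorname{Im}t|\lambda_j^2}$.

Suppose first that $\operatorname{Im}t$ is bounded away from zero. On the straight contours $\int|dz|/|\mathsf e(z)|\le C$, and the first bound follows. The second follows in the same way from (3.2).

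Otherwise we may assume that $|\operatorname{Re}t|$ is bounded away from zero. On the bent contours, with $u=\operatorname{Re}z$,
$$|\mathsf e(z)|^{-1}\le Ce^{2|\operatorname{Re}t|\varepsilon(2R-|u|)},\qquad\int\frac{1+\varepsilon^2u^2}{1+u^2}e^{-2|\operatorname{Re}t|\varepsilon|u|}|dz|\le C.$$
So the $M$ integrations contribute at most $C^ne^{C\varepsilon nR}$. For any $\eta>0$,
$$C\varepsilon nR\le\eta R^2+C_\eta\varepsilon^2n^2\le2\eta\sum_j\lambda_j^2+C'_\eta n.$$
Taking $\eta$ small proves the claim. ∎

The term $n=0$ occurs only if $b=0$. It is a fixed integral, and (3.2) shows that its finite-volume version differs from it by $O(e^{-cL})$.

*Proof of Theorem 1.1.* The hypotheses imply that $\varrho=\sup N/L$ is finite and that $K*\rho_L\to K*\rho$ uniformly. Hence $e^{\beta'u^2}\mathsf m_L\to e^{\beta'u^2}\mathsf m$ weakly for every $\beta'<\beta$.

We first treat the denominator. The kernel $K$ is positive definite, so the matrix $\big(K(\lambda_j-\lambda_k)/D_j\big)$ has nonnegative eigenvalues. Its row sums are at most $2\varrho/(1+2\varrho)$ and its trace is at most $2\varrho$. Therefore
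$$\det(1-K\mathsf m_L)\ge e^{-2\varrho(1+2\varrho)}.$$
The $n\times n$ determinants in the Fredholm series are continuous and bounded by $2^n$. Hence $\det(1-K\mathsf m_L)\to\det(1-K\mathsf m)>0$.

Part 1 now follows from Lemma 5.1.

For part 2, note that $L\varepsilon_n\ge cL^{1/3}$ for $1\le n\le N$. Since $\varphi_n$ is symmetric and vanishes on the diagonals, Proposition 3.2 and Lemma 5.1 give
$$C_{\boldsymbol\lambda}(x,t)=\mathcal C_{\rho_L}(x,t)+O\big(e^{-cL^{1/3}}\big).$$
Each term of $\mathcal C_{\rho_L}$ converges to the corresponding term of $\mathcal C_\rho$, and Lemma 5.1 provides a summable majorant. So $C_{\boldsymbol\lambda}\to\mathcal C_\rho$.

On the line $\operatorname{Im}t=-\eta$, the function $C_{\boldsymbol\lambda}$ is the Fourier transform of $e^{-\eta\omega}\Omega_{\boldsymbol\lambda}$, and its limit is continuous. Lévy's continuity theorem gives the weak convergence. The statement about boundary values follows from the continuity of (1.5) on $\mathcal D$.

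For part 3, let $\Psi$ be the normalized eigenfunction and $E$ its energy. By translation invariance, the energy of $\Phi(y)\Psi$, in the sense of quadratic forms, does not depend on $y$. Its integral over $y$ is $N$ times the expectation in $\Psi$ of the Hamiltonian of $N-1$ of the particles. This is at most $NE$, because the omitted terms are nonnegative. Since $\Omega_{\boldsymbol\lambda}$ has mass $N/L$, we obtain $\int\omega\,d\Omega_{\boldsymbol\lambda}\le0$. Consequently
$$\int_{\omega>0}\omega\,d\Omega_{\boldsymbol\lambda}\le\int_{\omega<0}|\omega|\,d\Omega_{\boldsymbol\lambda}\le\frac1\eta\int e^{-\eta\omega}d\Omega_{\boldsymbol\lambda}\le C.$$
Together with part 2, this shows that $\Omega_{\boldsymbol\lambda}\to\Omega$ weakly as finite measures. The Fourier transforms therefore converge at all real $(x,t)$ to a continuous function. By dominated convergence this function is the boundary value from $\operatorname{Im}t<0$, which is (1.5) for $t\neq0$. ∎

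*Proof of Corollary 1.2.* The ground state has $I_j=j-\frac{N+1}2$, so its rapidities are bounded. By (1.2), every limit point of $\rho_L$ is supported on a symmetric interval and satisfies $2\pi\rho=1+K*\rho$ there. This equation and the density determine the interval and $\rho$ [15]. That proves part 1.

For part 2, Proposition A.1 below shows that the hypotheses of the theorem hold in probability, for every exponent smaller than $\beta$. As the theorem applies to arbitrary sequences of states, $C_{\boldsymbol\lambda}$ converges in probability. For $O=\Phi$ and real $t$ we have $|C_{\boldsymbol\lambda}|\le N/L$, which is uniformly integrable. So the Gibbs averages converge as well. ∎

## 6. Conclusions and some open problems

Formula (1.5) plays the role, at finite coupling, of the Fredholm series of the impenetrable gas. It also shows that the limiting spectral measures depend on an eigenstate only through its rapidity distribution. Several questions remain.

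**Equal times.** Our bound on $\varphi_n$ is not uniform as $t\to0$. The equal-time field correlation function is the limit of (1.5), but we have not shown that this limit may be taken term by term.

**Asymptotics.** The constants grow with $|x|$ and $|t|$, so the theorem does not yield decay rates or threshold exponents. The series of [10, 12] are arranged differently, with asymptotics in view, and we make no claim about their convergence. Proposition 4.1 may be a starting point for it.

**More insertions and other models.** Correlation functions with three or more times require several layers of integration variables. It would also be interesting to find analogues of Definition 2.1 and Lemma 4.3 for the non-symmetric wavefunctions of [21] and for particles with spin.

## Appendix A. Gibbs states: calculations

Let $\mathbb P_L(\boldsymbol\lambda)=Z_L^{-1}e^{-\beta(E-hN)}$ on Bethe states, where $h$ is the chemical potential. The Yang–Yang equation
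$$v(u)=\beta(u^2-h)-\frac1{2\pi}(K*\ell)(u),\qquad\ell=\log(1+e^{-v}),$$
has a solution with $v-\beta u^2$ bounded [22]. For every $\beta>0$ and $h\in\mathbb R$ one has $L^{-1}\log Z_L\to\frac1{2\pi}\int\ell$ [3, 2].

Put $\vartheta=(1+e^v)^{-1}$. Since $\sup\vartheta<1$ and $\int K=2\pi$, the equation $2\pi\rho=\vartheta\,(1+K*\rho)$ has a unique solution among finite measures.

**Proposition A.1.** *Under $\mathbb P_L$, the density $N/L$ is uniformly integrable, $\int e^{\beta'u^2}d\rho_L$ is bounded in probability for every $\beta'<\beta$, and $\rho_L\to\rho$ weakly in probability.*

*Proof.* The pressure is finite for all parameters. So the exponential Chebyshev inequality gives the first claim. It also gives a constant $A$ such that the event $N,E\le AL$ has probability tending to one. We work on this event, where $|\lambda_j-2\pi I_j/L|\le\pi A$.

*Moments.* Replace $I_j$ by a vacant quantum number $I'$ with $|I'|\le AL+1$. There are at least $AL$ choices. Applying (1.2) to the largest and the smallest displacement shows that every other rapidity moves by at most $2\pi/L$. Hence the new state $\boldsymbol\lambda'$ has energy at most $E-\lambda_j^2+C$, and
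$$\mathbb P_L(\boldsymbol\lambda)\le Ce^{-\beta\lambda_j^2}\,\mathbb P_L(\boldsymbol\lambda').$$
The original state is recovered from $\boldsymbol\lambda'$, the value $I_j$, and the choice of $I'$ among at most $AL$ occupied quantum numbers. Averaging over $I'$, the expectation of $\sum_je^{\beta'\lambda_j^2}$ on our event is at most
$$C\sum_{I\in\frac12\mathbb Z}e^{-(\beta-\beta')(2\pi|I|/L-\pi A)_+^2}\le CL.$$

*Convergence.* Put $\zeta(y)=Y^{-1}(Ly)$ and $y_j=2\pi I_j/L$. Then $\lambda_j=\zeta(y_j)$, the function $\zeta$ is $1$-Lipschitz, and $|\zeta(y)-y|\le\pi A$. Since $\sum_j(K*\ell)(\lambda_j)=\int\ell\,(Y'-L)$, the Yang–Yang equation and the formula for $Z_L$ give
$$\mathbb P_L(\boldsymbol\lambda)=\exp\Big(o(L)-\sum_jv(\zeta(y_j))-\frac L{2\pi}\int\ell(\zeta(y))\,dy\Big).$$

Fix a small $\alpha>0$. By the Arzelà–Ascoli theorem there is a finite set of functions $\zeta^\circ$, with the same two bounds, such that every $\zeta$ is within $\alpha$ of one of them on $[-1/\alpha,1/\alpha]$. Replacing $\zeta$ by $\zeta^\circ$ changes the exponent by at most $C\alpha L$. Here we use $|v'(u)|\le C(1+|u|)$, $\sum y_j^2\le CL$ and the Gaussian decay of $\ell$ and $\ell'$.

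Replacing the integral by a Riemann sum then gives
$$\mathbb P_L(\boldsymbol\lambda)\le e^{C\alpha L+o(L)}\,\mathbb P^\circ(\mathbf I).$$
Under $\mathbb P^\circ$ the integers, or the half-odd integers, $I$ are occupied independently with probabilities $\vartheta(\zeta^\circ(2\pi I/L))$.

Let $\phi\in C_c^1(\mathbb R)$ and $\kappa>0$. By Hoeffding's inequality, for large $L$ the event
$$\Big|\frac1L\sum_j\phi(\zeta^\circ(y_j))-\frac1{2\pi}\int(\phi\vartheta)(\zeta^\circ(y))\,dy\Big|>\kappa$$
has $\mathbb P^\circ$-probability at most $2e^{-c\kappa^2L}$, with $c$ independent of $\alpha$. Choose $\alpha$ small compared with $\kappa^2$, return from $\zeta^\circ$ to $\zeta$, and substitute $u=\zeta(y)$. We find that
$$\int\phi\,d\rho_L-\frac1{2\pi}\int\phi\,\vartheta\,(1+K*\rho_L)\,du\to0$$
in probability. On our event the $\rho_L$ lie in a weakly compact set, and the limiting equation has $\rho$ as its only solution. ∎
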